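\documentclass[leqno,10pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[totalheight=24cm,totalwidth=17cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\Gm{\mathbb G_m}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cF{\mathcal F}\def\cI{\mathcal I}
\def\cK{\mathcal K}\def\cO{\mathcal O}
\def\m{\mathfrak m}\def\p{\mathfrak p}\def\sg{\sigma}
\def\id{\mathrm{id}}\def\Inv{\mathrm{Inv}}\def\Gal{\mathcal Gal}

\title{Curvatures and Galois groupoids of nonlinear $q$-difference equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the analogue of the Grothendieck--Katz conjecture for nonlinear $q$-difference systems in characteristic zero, of any order and for any $q$ that is not a root of unity. A dominant rational self-map $f$ of an arbitrary variety satisfies $f^n\equiv\id$ modulo $q^n-1$ for all $n$ if and only if it is the value at $q$ of a rational action of $\Gm$. It follows that a system $Y(qx)=F(x,Y(x))$ has zero curvature if and only if a birational change of unknowns makes it trivial. It also follows that the transversal part of the algebraic Galois groupoid of any such system is the smallest algebraic $D$-groupoid containing the curvatures. This removes the linearity assumption from theorems of Di Vizio and Hardouin.
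\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

In this paper we extend to nonlinear systems the arithmetic description of the Galois groups of $q$-difference equations. The curvatures of a system
\begin{equation}\label{eq:syst}
Y(qx)=F(x,Y(x)),\qquad F\in K(x,Y)^\nu,\quad \det(\partial F/\partial Y)\neq0,
\end{equation}
are the reductions modulo $q^n-1$ of the iterates $f^n$ of the map $f(x,Y)=(qx,F(x,Y))$.

A linear system has a basis of rational solutions if and only if almost all its curvatures are trivial. This was proved by Di Vizio over number fields \cite{DV}, and by Di Vizio and Hardouin in general (see \cite{DH22}). They deduced that the parameterized generic Galois group is the smallest differential group containing the curvatures \cite[Theorem 2.4]{DH12}. They then identified its solutions with those of the transversal part of the Malgrange--Granier groupoid \cite[Corollary 4.10]{DH12}. Both the groupoid \cite{Mal,Gra,CD} and the curvatures make sense for every system \eqref{eq:syst}. As far as we know, they have only been related in the linear case. The corresponding question for differential equations is the conjecture of Ekedahl, Shepherd-Barron and Taylor, which is known in special cases (see \cite{Bost,LL}).

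Here we prove that \emph{a dominant rational self-map has zero curvature if and only if it is the value at $q$ of a rational action of $\Gm$} (Theorem \ref{thm:main}). There is no assumption on the variety, on the singularities of the map or on the existence of solutions. As a consequence, \emph{the transversal part of the algebraic Galois groupoid of \eqref{eq:syst} is the smallest algebraic $D$-groupoid that contains the curvatures} (Theorem \ref{thm:katz}).

In the linear case one first shows that $x=0$ is a regular singularity with trivial exponents, and then applies a rationality criterion to the formal solutions. The first step is the main difficulty for a nonlinear system, since no formal classification is available and all the fixed points of $f$ may be points of indeterminacy. We replace it by two arguments. In \S\ref{sec:unif} we prove an equivariant local uniformization theorem for the valuations preserved by $f$. In \S\ref{sec:formal} we patch these uniformizations into a model on which $f$ is regular at all the fixed points that contribute to the holomorphic Lefschetz formula. For a rationally connected variety, this formula forces a fixed component whose multipliers are all positive powers of $q$, and hence a formal general solution. In \S\ref{sec:rat} we show that this solution is rational, adapting the method of \cite{DV}, and we pass to arbitrary varieties. The application to the groupoid is in \S\ref{sec:groupoid}.

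\section{Curvatures of nonlinear $q$-difference systems}\label{sec:curv}

Let $K$ be a finitely generated extension of $\Q$ and let $q\in K^*$ be not a root of unity. Any complex system is defined over such a field. Let $L$ be the function field of a geometrically integral $K$-variety, $f$ a dominant rational self-map of this variety, and $\sg=f^*:L\to L$.

An \emph{integral model} is a smooth affine scheme with function field $L$ and geometrically integral fibers over a finitely generated ring $\Lambda\ni q^{\pm1}$ with fraction field $K$. Let $\cA$ be the localization of its coordinate ring at the elements that are nonzero on every fiber. After inverting an element of $\Lambda$, we may and do assume that $\sg(\cA)\subset\cA$ and that $f$ is dominant on every fiber. Any two integral models give the same ring $\cA$ after such a localization.

\begin{defn}\label{defn:curv}
The \emph{$n$-th curvature} is the endomorphism $\sg^n$ of $\cA/(q^n-1)$. An element $H\in L$ is \emph{fixed by the curvatures} if, for some integral model,
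\[
H\in\cA\quad\text{and}\quad \sg^nH-H\in(q^n-1)\cA\quad\text{for all }n\geq1.
\]
We say that $f$ has \emph{zero curvature} if every $H\in L$ is fixed by the curvatures.
\end{defn}

The elements fixed by the curvatures form a $\sg$-stable subfield of $L$. If $f$ has zero curvature, then one model works for all $H\in\cA$, by finite generation. A congruence in $\cA$ modulo an ideal of $\Lambda$ holds on every open subset of the model where its terms are defined. Indeed, a fiberwise dense open subset of a smooth scheme is schematically dense after any base change. By faithful flatness, an element of a $\sg$-stable intermediate field $L'$ is therefore fixed by the curvatures of $L'$ if and only if it is fixed by those of $L$.

\begin{rmk}\label{rmk:places}
This is the condition ``$\sg^{\kappa_v}\equiv\id$ modulo $\phi_v$ for almost all $v$'' of \cite[\S2]{DH12}, where $\kappa_v$ is the order of $q$ at the place $v$. One implication holds because $\phi_v$ divides $q^{\kappa_v}-1$. For the other, remove the exceptional places by localizing $\Lambda$. If $q$ is transcendental, then $q^n-1$ is a product of distinct $\phi_v$, and one concludes by generic flatness. If $q$ is algebraic, invert also $2$ and the ramified primes. For $v\mid p$ and $\kappa_v\mid n$, the $v$-part of $q^n-1$ is then $p^e\phi_v$, where $p^e$ is the $p$-part of $n$. Writing $\sg^{\kappa_v}=1+\phi_vD$, we find $\sg^{p^e\kappa_v}\equiv1$ modulo $p^e\phi_v$.
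\end{rmk}

The main result of the paper is the following.

\begin{thm}\label{thm:main}
The following assertions are equivalent.
\begin{enumerate}
\item[\rm(i)] The map $f$ has zero curvature.
\item[\rm(ii)] The map $f$ is the value at $q$ of a rational action of $\Gm$. That is, $f$ is birational and for every $H\in L$ there is $H(T)\in L(T)$ such that $\sg^nH=H(q^n)$ for all $n\in\Z$.
\end{enumerate}
If there is $x\in L^*$ with $\sg x=qx$, they are also equivalent to:
\begin{enumerate}
\item[\rm(iii)] $L=L^\sg(x)$, where $L^\sg$ is the field of invariants of $\sg$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:groth}
The system \eqref{eq:syst} has zero curvature if and only if there is a change of unknowns $Z=H(x,Y)$, birational over $K(x)$, which transforms it into $Z(qx)=Z(x)$.
\end{cor}

\begin{proof}
Such a change of unknowns gives (iii). Conversely, (iii) says that a model of $L^\sg$ becomes birational to $\mathbb A^\nu$ over $K(x)$. Specializing $x$ at a general element of $K$ shows that $L^\sg=K(H_1,\dots,H_\nu)$ for some $H_i$.
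\end{proof}

\begin{proof}[Proof of the easy implications in Theorem \ref{thm:main}]
Assume (ii). Write $H(T)=A(T)/B(T)$ in lowest terms, with the lowest monomial of $B$ equal to $T^{i_0}$. Choose a model such that $A,B\in\cA[T]$ and $B(1)\in\cA^*$. Reducing $B(q^n)\sg^nH=A(q^n)$ modulo $q^n-1$ gives (i). Applying $\sg$ to the coefficients of $H(T)$ gives $H(qT)$. So $\sg$ multiplies the coefficients of $T^i$ in $A$ and $B$ by $q^{i-i_0}$. They lie in $x^{i-i_0}L^\sg$, which gives (iii). Clearly (iii) implies (ii).
\end{proof}

The implication (i)$\Rightarrow$(ii) occupies \S\S\ref{sec:unif}--\ref{sec:rat}. Let $k$ be an algebraic closure of $K$. Finitely many objects over $k$ spread out over a finitely generated ring $\Lambda\subset k$. We say that a property holds \emph{for general $s$} if it holds at all closed points $s$ of a dense open subset of $\operatorname{Spec}\Lambda$. A subscript $s$ denotes the geometric fiber. Zero curvature implies:
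\begin{equation}\label{eq:order}
\text{for general $s$, the order of $f_s$ is finite and divides that of $q_s$.}
\end{equation}
We call $(L,\sg)$ \emph{residually periodic} if $f_s$ has finite order for general $s$. This forces $f$ to be birational, and it passes to $\sg$-stable subfields. We will also use the following fact:
\begin{equation}\label{eq:coprime}
\text{for any $\Lambda$ and any $e\geq1$, there is a closed point $s$ where the order of $q_s$ is prime to $e$.}
\end{equation}
Indeed, the equation $u+u'=1$ has finitely many solutions in $\Lambda^*$ \cite[Chapter 8]{Lang}, so $q^n-1$ is a unit for only finitely many $n$.

\section{Uniformization of invariant valuations}\label{sec:unif}

In \S\S\ref{sec:unif} and \ref{sec:formal} the field $L$ is finitely generated over $k$, the map $\sg$ is a $k$-automorphism, and valuations are trivial on $k$. A ring $B$ is \emph{stable} if $\sg B=B$. Given a valuation ring $V$, a \emph{chart} is a local ring essentially of finite type over $k$ and dominated by $V$. It is a chart \emph{of $L$} if its fraction field is $L$. We write $B[S]_V$ for the localization of $B[S]\subset V$ at the center of $V$.

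\begin{thm}\label{thm:unif}
Let $(L,\sg)$ be residually periodic and let $V$ be a stable valuation ring of $L$. Then every finite subset of $V$ is contained in a stable regular chart of $L$.
\end{thm}

We start with two elementary lemmas.

\begin{lemma}\label{lemma:blowup}
Let $V$ be a stable valuation ring of any difference field, $B$ a noetherian local ring dominated by $V$, and $J$ a finite set of nonzero elements whose orbit $\sg^\Z J$ lies in $B$. Then the valuation is constant on the orbit of each $g\in J$. If $h\in J$ has minimal valuation, then $B'=B[\sg^\Z J/h]_V$ is essentially of finite type over $B$, the $\sg^jh/h$ are units of $B'$, and $B'$ contains the orbits of all the $\sg^jg/h$. In particular $B'$ is stable if $B$ is.
\end{lemma}

\begin{proof}
The valuations of the $\sg^jg$, $j\in\Z$, are constant or strictly monotone. They have a minimum because $B$ is noetherian, so they are constant. The ideal generated by $\sg^\Z J$ is finitely generated. The elements $\sg^jh/h$ of $B'$ are units of $V$, hence of $B'$. Finally $\sg^i(\sg^jg/h)=(\sg^{i+j}g/h)/(\sg^ih/h)$.
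\end{proof}

It is therefore enough to find one stable chart of $L$. The lemma enlarges it so as to contain a given finite set. A resolution of singularities that commutes with open immersions \cite[Theorem 3.36]{Kol07} then makes it regular.

\begin{lemma}\label{lemma:rec}
Let $R$ be a local domain and let $\lambda_{ij}\in R$, for $0\le i\le n$ and $j\in\Z/\ell$. Suppose that $I=\{i:\lambda_{ij}\in R^*\}$ is nonempty and independent of $j$. If the equations $\sum_i\lambda_{ij}w_{j+i}=0$ have $n$ linearly independent solutions $(w_j)_{j\in\Z/\ell}$ in the fraction field of $R$, then $0,n\in I$.
\end{lemma}

\begin{proof}
We may replace $R$ by a valuation ring dominating it. The integral solutions form a direct summand of $R^\ell$, so their reductions span a space of dimension at least $n$. These reductions satisfy a recurrence of order $\max I-\min I$ with invertible extreme coefficients. Hence $\max I-\min I\ge n$.
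\end{proof}

\subsection{Valuations of rank one}

Here $(L,\sg)$ is residually periodic and the stable ring $V$ is defined by a nontrivial real absolute value.

\begin{lemma}\label{lemma:isom}
The automorphism $\sg$ is an isometry.
\end{lemma}

\begin{proof}
We have $|\sg g|=|g|^\rho$ for some $\rho>0$ and all $g$. If $\rho\ne1$, we may assume $\rho>1$. By a theorem of Xie \cite{Xie}, the first dynamical degree $\lim_j(\deg f^j)^{1/j}$ is lower semicontinuous in flat projective families of dominant rational maps over an integral noetherian scheme. It equals $1$ for general $s$. So $d_N=\max_{0\le j\le N}\deg f^j$ grows subexponentially.

Let $m$ be the transcendence degree of $L$, and take $g$ with $|g|\neq0,1$. The monomials of degree at most $D$ in each of $g,\sg^Ng,\dots,\sg^{mN}g$ have poles bounded by one divisor of degree $O(Dd_{mN})$. They thus span a space of dimension $O((Dd_{mN})^m)$, and they are linearly dependent for some $D=O(d_{mN}^m)$. Two monomials in a relation have the same absolute value. This gives $\sum_ic_i\rho^{iN}=0$ with integers $c_i\in[-D,D]$, not all zero. Hence $\rho^N\le1+D$, which is false for large $N$.
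\end{proof}

For a polynomial $Q(Z_0,\dots,Z_r)$ we write $Q(z)$ for $Q(z,\sg z,\dots,\sg^rz)$, and $\partial_i$ for $\partial/\partial Z_i$. If $\sg b=b$, then $Q(a+bZ)$ denotes the polynomial obtained by substituting $\sg^ia+bZ_i$ for $Z_i$.

\begin{lemma}\label{lemma:big}
There is an algebraically closed extension $\cK$ of $L$, with a real absolute value and an isometric automorphism $\sg$ extending those of $L$, whose valuation ring $\cO$ has the following properties.
\begin{enumerate}
\item[\rm(a)] Every positive real number is $|b|$ for some $b\in\cK^\sg$.
\item[\rm(b)] Let $Q\in\cO[Z_0,\dots,Z_r]$ and $z\in\cO$ satisfy $|\partial_0Q(z)|=|\partial_rQ(z)|=1$ and $|Q(z)|<1$. Then there is $z'\in\cO$ with $Q(z')=0$ and $|z'-z|\le|Q(z)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
By taking unions of chains, it suffices to meet each requirement in some extension. Recall that an isometry extends to an isometry of algebraic closures. For (a), adjoin an invariant indeterminate with a Gauss norm.

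For (b), let $\varepsilon=Q(z)\ne0$. The equation $\varepsilon^{-1}Q(z+\varepsilon w)=0$ in the unknowns $w_i=\sg^iw$ has integral coefficients. Its reduction is affine, with nonzero coefficients of $w_0$ and $w_r$. Adjoin indeterminates $w_0,\dots,w_{r-1}$ with the Gauss norm, and solve for an integral $w_r$ in the algebraic closure by Hensel's lemma. The residues of $w_1,\dots,w_r$ are algebraically independent. So $w_i\mapsto w_{i+1}$ extends $\sg$ to an isometry, which extends to an automorphism of the algebraic closure.
\end{proof}

A \emph{germ} is the strict henselization $B^{sh}\subset\cO$ of a normal chart $B\subset\cO$. It is a noetherian normal local domain. Given a germ $R=B^{sh}$ and a finite set $S\subset\cO$, there is a smallest germ $R\langle S\rangle$ containing both. It is obtained from $B[S]$ by normalization, localization and strict henselization. If $R$ is stable and $\sg^{\pm1}S\subset R\langle S\rangle$, then $R\langle S\rangle$ is stable. Likewise, the smallest germ containing two stable germs is stable.

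The union $E$ of the fraction fields of the stable germs is thus a stable subfield of $\cK$, containing $\cK^\sg$. By Lemma \ref{lemma:blowup}, its valuation ring $\cO_E=E\cap\cO$ is the union of the stable germs.

\begin{lemma}\label{lemma:hensel}
If $z\in\cO$ and $Q\in\cO_E[Z_0,\dots,Z_r]$ satisfy $Q(z)=0$ and $|\partial_0Q(z)|=|\partial_rQ(z)|=1$, then $z\in E$.
\end{lemma}

\begin{proof}
Let $R$ be a stable germ containing the coefficients of $Q$, and $R'=R\langle z,\dots,\sg^rz\rangle$. Applying $\sg^{\pm1}$ to $Q(z)=0$ shows that $\sg^{r+1}z$ and $\sg^{-1}z$ are residually simple roots of polynomials over $R'$. They lie in $R'$ by Hensel's lemma, so $R'$ is stable.
\end{proof}

The use of a polynomial of minimal degree in the next proof goes back to Kaplansky, and to B\'elair, Macintyre and Scanlon \cite{BMS} for difference fields.

\begin{lemma}\label{lemma:dense}
Every $y\in L$ lies in the closure of $E$.
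\end{lemma}

\begin{proof}
Let $P\ne0$ be a polynomial over $k$ with $P(y)=0$. Suppose that $\delta=\inf_{a\in E}|y-a|$ is positive.

We first show that the infimum is attained. Write $Q_\alpha=\partial^\alpha Q/\alpha!$. Call a nonconstant polynomial $Q$ over $E$ \emph{small} if $|Q(y)|\le\max_{\alpha\ne0}|Q_\alpha(y)|\delta^{|\alpha|}$. The polynomial $P$ is small. Let $Q$ be small of minimal degree. Its derivatives are not small and the residue characteristic is zero, so
\begin{equation}\label{eq:strict}
|Q_{\alpha+\beta}(y)|\,\delta^{|\beta|}<|Q_\alpha(y)|\qquad\text{whenever }\alpha,\beta\ne0\text{ and }Q_\alpha\ne0.
\end{equation}
Let $\lambda=\max_i|\partial_iQ(y)|>0$, and let $I$ be the set of indices where this maximum is attained. By \eqref{eq:strict} we have $|Q(y)|\le\lambda\delta$.

Write $y=a+bz$ with $a\in E$, $b\in\cK^\sg$, $|z|=1$ and $|b|$ close to $\delta$. We may suppose $|b|>\delta$. By \eqref{eq:strict}, $|Q_\alpha(a)|=|Q_\alpha(y)|$ for $\alpha\neq0$. Moreover all the nonconstant terms of $Q(a+bZ)$, except the terms in $Z_i$ with $i\in I$, have coefficients of absolute value at most $\lambda\delta$. Therefore
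\[
\Big|Q(a)+b\sum_{i\in I}\partial_iQ(a)\,\sg^iz\Big|\le\lambda\delta .
\]
Divide by $b\,\partial_iQ(a)$ for some $i\in I$, and apply $\sg^{-\min I}$. Lemma \ref{lemma:big}(b) gives an exact solution $z'$ of the resulting affine equation with $|z'-z|\le\delta/|b|$. By Lemma \ref{lemma:hensel}, $z'\in E$. So $a+bz'$ attains the infimum.

Now write $y=a+bz$ as above, with $|b|=\delta$. Normalizing $P(a+bZ)$ shows that the residue of $z$ satisfies a nonzero difference polynomial over the residue field of $E$. Choose one of minimal order $r$, and then of minimal degree. Its derivatives $\partial_0$ and $\partial_r$ do not vanish at the residue of $z$. Lift it to $\cO_E$ and apply the same two lemmas. We get $z'\in E$ with $|z'-z|<1$, hence $|y-a-bz'|<\delta$, a contradiction.
\end{proof}

\begin{lemma}\label{lemma:tame}
We have $L\subset E$.
\end{lemma}

\begin{proof}
Let $y\in V\smallsetminus k$ and $y_j=\sg^jy$. We may replace $L$ by the subfield generated by the $y_j$. So assume that $L=k(y_0,\dots,y_N)$ has transcendence degree $n\le N$. Let $P\in k[Y_0,\dots,Y_n]$ be irreducible with $P(y)=0$. Then $\partial_0P(y)\,\partial_nP(y)\ne0$. Let $\lambda=\max_i|\partial_iP(y)|$, and let $I$ be the set of indices where this maximum is attained.

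The loci $X$ of $(y_0,\dots,y_N)$ and $\Gamma$ of $(y_0,\dots,y_{N+1})$ are generically smooth components of the schemes defined by the equations $P(Y_j,\dots,Y_{j+n})=0$. Moreover $\Gamma$ is the graph of $f$ on $X$. So there is $g\in k[Y_0,\dots,Y_{N+1}]$, with $g(y)\neq0$, such that the following holds over $k$ and for general $s$.
\begin{itemize}
\item[$(*)$] If $(u_0,\dots,u_{N+1})$ satisfies these equations and $g(u)\ne0$, then $\partial_0P$ and $\partial_nP$ vanish at no $(u_j,\dots,u_{j+n})$. Furthermore $(u_0,\dots,u_N)$ lies on $X$, and $f$ is regular at this point and maps it to $(u_1,\dots,u_{N+1})$.
\end{itemize}

Choose $b\in\cK^\sg$ with $0<|b|<\min(\lambda,|g(y)|)$. By Lemma \ref{lemma:dense}, $y=a+bz$ with $a\in\cO_E$ and $z\in\cO$. Fix $i_0\in I$. Taylor's formula gives
\begin{equation}\label{eq:taylor}
P(a+bZ)=b\,\partial_{i_0}P(a)\,Q(Z),\qquad g(a+bZ)=g(a)(1+\Theta(Z)),
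\end{equation}
where $\partial_{i_0}P(a)g(a)\ne0$ and $Q,\Theta$ have coefficients in $\cO_E$. Modulo the maximal ideal, $\Theta\equiv0$ and $Q\equiv c+\sum_{i\in I}\lambda_iZ_i$ with units $\lambda_i$. If $0,n\in I$, then $z\in E$ by Lemma \ref{lemma:hensel}, and we are done. We prove that $0,n\in I$ by constructing an orbit of $f_s$.

Let $R=B^{sh}$ be a stable germ such that $B$ contains $b,a,\dots,\sg^{N+1}a$ and the coefficients of $Q$ and $\Theta$. Write $B$ as the local ring of a normal variety $U$ along a subvariety $W$. Since $\sg R=R$, some chart contained in $R$ is \'etale over both $B$ and $\sg B$. So $\sg$ is given by two \'etale maps $(U_1,W_1)\to(U,W)$. Spread them out. For general $s$, the strict henselization $R_s$ of $U_s$ along $W_s$ is a local domain, and the two maps induce an automorphism $\sg_s$ of $R_s$. Our finitely many elements reduce to $R_s$, compatibly with $\sg$ and with \eqref{eq:taylor}. Units, nonunits and nonzero elements among them remain so.

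Take $\ell>N$ with $f_s^\ell=\id$. In the unknowns $z_0,\dots,z_{\ell+N}$, consider the system
\[
(\sg_s^jQ)(z_j,\dots,z_{j+n})=0,\qquad 0\le j\le\ell+N-n,
\]
where $\sg_s$ acts on the coefficients. Its reduction is affine and in echelon form, so it has a solution in $R_s$ by Hensel's lemma. Put $u_j=\sg_s^ja+bz_j$. By \eqref{eq:taylor} and $(*)$, the points $(u_j,\dots,u_{j+N})$, $0\le j\le\ell$, form an orbit of $f_s$ over the fraction field of $R_s$, along which $f_s$ is regular. The differential of $f_s^\ell$ at the first point is the identity. This says that all the solutions of the recurrence of order $n$
\[
\sum_i\partial_i(\sg_s^jQ)(z_j,\dots,z_{j+n})\,w_{j+i}=0
\]
are $\ell$-periodic. Its $i$-th coefficient is a unit exactly when $i\in I$. Lemma \ref{lemma:rec} gives $0,n\in I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unif} in rank one]
Let $A_0\subset V$ be a finitely generated $k$-algebra with fraction field $L$. By Lemma \ref{lemma:tame}, there is a stable germ $B^{sh}$ with $A_0\subset B$. The orbit of $A_0$ lies in $B^{sh}\cap\operatorname{Frac}B=B$.

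By the flattening theorem \cite[5.2.2]{RG}, there are a finite set $J\subset A_0$ and an element $h\in J$ of minimal valuation such that $B'=B[J/h]_\cO$ is flat over $A=A_0[J/h]_V$. The extension is local, hence faithfully flat, so $B'\cap L=A$. Thus $A$ contains the orbit of $A_0$. By Lemma \ref{lemma:blowup}, $A[\sg^\Z J/h]_V$ is a chart of $L$ that contains the orbits of its generators. It is stable.
\end{proof}

\subsection{Valuations of arbitrary rank}

As for ordinary local uniformization \cite{NS}, the general case follows from rank one.

\begin{proof}[End of the proof of Theorem \ref{thm:unif}]
We argue by induction on the transcendence degree, and we may assume $V\ne L$. The valuation ring of rank one containing $V$ is stable. Let $(A,\p)$ be a stable regular chart of $L$ for this ring. The field $\bar L=A/\p$ is residually periodic and has smaller transcendence degree. We have $\p\subset\m_V$, and the image $\bar V$ of $A\cap V$ is a stable valuation ring of $\bar L$. The theorem holds for $\bar V$.

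Let $e\in\p/\p^2$ be nonzero, and let $\sum_{i=0}^n\lambda_i\sg^ie=0$ be a relation over $\bar L$ with $n$ minimal. Normalize it so that the $\lambda_i$ lie in $\bar V$ and one of them is a unit. They then lie in a stable chart of $\bar L$, which we reduce at a general $s$. Since $f_s$ has finite order, the sequence $\sg^je$ becomes periodic. Its coordinates give $n$ independent periodic solutions of $\sum_i\sg^j(\lambda_i)w_{j+i}=0$. By Lemma \ref{lemma:rec}, $\lambda_0$ and $\lambda_n$ are units. So the orbit of $e$ spans a finitely generated $\bar V$-module. It follows that $\p/\p^2$ contains a stable $\bar V$-lattice. Let $t=(t_1,\dots,t_r)$ be elements of $\p$ lifting a basis of this lattice.

Choose a chart $A_0\subset A$ for $V$, containing $t$, of which $A$ is a localization. By adding generators, arrange that its image in $\bar L$ is stable and contains the entries of the matrices of $\sg^{\pm1}$ on the lattice. Choose $h\in A_0\smallsetminus\p$ such that $t$ generates $\p\cap A_0[1/h]$ and $\sg^{\pm1}$ maps the generators of $A_0$ into $A_0[1/h]$. By Lemma \ref{lemma:blowup} in $\bar L$, there are finitely many $h_i\in A_0$ such that the image $\bar A_1$ of $A_1=A_0[h_i/h]_V$ is stable and $\sg^{\pm1}\bar h/\bar h\in\bar A_1^*$.

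Let $D$ be the localization of $A_1[1/h]$ at $1+(t)A_1[1/h]$. Then $\p\cap D=(t)D$ and $\p^2\cap D=(t)^2D$. An element of $D$ is a unit if and only if its image in the stable ring $\bar A_1[1/\bar h]$ is a unit. Since $D$ is a localization of $A_0$, it follows that $D$ is stable. Hence, for the finitely many generators $a$ of $A_1$,
\[
\sg^{\pm1}a\in A_1+(t)D,\qquad \sg^{\pm1}h/h\in A_1^*+(t)D,\qquad \sg^{\pm1}t_i\in(t)A_1+(t)^2D.
\]
Put $A_M'=A_1[t/h^M]_V$. There is $M_0$ such that the elements of $D$ occurring in these relations lie in $h^{-M_0}A'_M$ for all $M\ge M_0$. For such $M$, the relations show that $\sg^{\pm1}a\in A'_M$, that $\sg^{\pm1}h/h$ is a unit of $A'_M$, and that $\sg^{\pm1}(t_i/h^M)\in A'_M$. So $A'_M$ is a stable chart of $L$.
\end{proof}

\section{Existence of a formal general solution}\label{sec:formal}

The aim of this section is the following result. We extend $\sg$ to $L(x)$, where $x$ is a new indeterminate, by $\sg x=qx$.

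\begin{thm}\label{thm:source}
Suppose that $f$ has zero curvature and that the smooth projective models $X$ of $L$ satisfy $H^i(X,\cO_X)=0$ for $i>0$. Then $L(x)$ has a stable divisorial valuation ring, with uniformizer $x$, on whose residue field $\sg$ acts trivially.
\end{thm}

Let $\cF(\sg)$ be the set of valuation rings $V$ of $L$ such that $\sg g-g\in\m_V$ for all $g\in V$. These rings are stable. They form a closed, hence quasi-compact, subset of the Riemann--Zariski space. A projective model $X$ of $L$ is \emph{good at} $V\in\cF(\sg)$ if its local ring $\cO_{X,V}$ at the center of $V$ is stable. This means that $f$ is a local isomorphism at the center, so it is an open condition on $V$.

\begin{lemma}\label{lemma:patch}
If $(L,\sg)$ is residually periodic, some smooth projective model is good at every $V\in\cF(\sg)$.
\end{lemma}

\begin{proof}
Functorial resolution preserves goodness. By Theorem \ref{thm:unif} and quasi-compactness, it suffices to construct, from two models $X$ and $X'$, a model that is good wherever $X$ or $X'$ is.

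Let $I\neq0$ be an ideal sheaf on a model. At a good center, the increasing sums $\sum_{|j|\le N}\sg^jI$ become stationary. The condition that two consecutive sums agree is open, so one $N$ works for all good centers. Let $I^\sharp$ be an ideal sheaf that agrees with this sum near these centers. By Lemma \ref{lemma:blowup}, the blow-up of $I^\sharp$ is good at the same valuations, and in its local rings $I$ and $I^\sharp$ generate the same stable principal ideal.

The join $Y$ of $X$ and $X'$ is the blow-up of an ideal $J$ of $X$, and of an ideal $I$ of $X'$. For large $e$ there is an ideal $I_1$ of $X'$ with $I_1\cO_Y=JI^e\cO_Y$. Let $Y_1$ be the blow-up of $I^\sharp I_1^\sharp\cO_Y$. It is also the blow-up of an ideal $J_1$ of $X$ with $J_1\cO_Y=I^\sharp I_1^\sharp J^{e'}\cO_Y$, for large $e'$. If $X'$ is good at $V$, then $\cO_{Y_1,V}$ is a local ring of the blow-up of $I^\sharp I_1^\sharp$ on $X'$. So it is stable, and so are the principal ideals generated in it by $I$ and $I_1$, hence by $J$ and $J_1$.

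Take the closure in $Y_1\times X^{2N+1}$ of the graph of $(f^j)_{|j|\le N}$. Let $X''$ be its blow-up along the sum of the $2N+1$ inverse images of $J_1$. If $X'$ is good at $V$, then $\cO_{X'',V}=\cO_{Y_1,V}$. If $X$ is good at $V$ and $N$ is large, then $\cO_{X'',V}$ is a local ring of the blow-up of $J_1^\sharp$ on $X$. In both cases $X''$ is good at $V$.
\end{proof}

From now on $f$ has zero curvature, $X$ is as in Lemma \ref{lemma:patch}, and $Z\subset X$ is the set of centers of $\cF(\sg)$. The set $Z$ is closed, because the map from the Riemann--Zariski space to $X$ is closed.

\begin{lemma}\label{lemma:fixed}
\begin{enumerate}
\item[\rm(a)] At each closed point of $Z$ there are formal coordinates $t_i$ with $\sg t_i=q^{a_i}t_i$, $a_i\in\Z$.
\item[\rm(b)] The set $Z$ is smooth and, for every $e\geq1$, it is the fixed scheme of $f^e$ in a neighborhood of $Z$.
\item[\rm(c)] $\cF(\sg^e)=\cF(\sg)$ for every $e\ge1$.
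\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $z\in Z$ be closed, and let $A$ be the matrix of $\sg$ on $\cO_{X,z}/\m_z^N$. Over a suitable $\Lambda$ we have $A^n\equiv1$ modulo $q^n-1$ for all $n$. By the linear theorem \cite[Theorem 2.1]{DH12}, the system $Y(qx)=AY(x)$ has an invertible rational solution. Its Laurent coefficients satisfy $AY_j=q^jY_j$, and their columns span the whole space. So $A$ is diagonalizable with eigenvalues in $q^\Z$. Let $N$ tend to infinity.

(b) Let $z$ be a closed fixed point at which $f$ is a local isomorphism. An invariant full flag of linear subspaces in the exceptional divisor over $z$ defines a stable valuation ring with residue field $k$. So $z\in Z$. Thus $Z$ is the fixed set of $f$ near $Z$, and (b) follows from (a).

(c) Let $V\in\cF(\sg^e)$ and $g\in V$. By Theorem \ref{thm:unif}, $g$ lies in a regular chart $B$ of $L$ that is stable under $\sg^e$. The action of $\sg^e$ on its residue field is trivial. If $\sg g-g\notin\m_B$, then $\sg g-g$ is a unit or has a polar divisor through the center, and the same holds for general $s$. By \eqref{eq:order} and \eqref{eq:coprime}, we can choose such an $s$ for which $f_s$ is a power of $f_s^e$. Then $f_s$ preserves the reduction of $B$ and acts trivially on its residue field, a contradiction. So $V\in\cF(\sg)$. The other inclusion is clear.
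\end{proof}

For a component $W$ of $Z$, the conormal bundle splits into eigenbundles with eigenvalues $q^a$, $a\ne0$. Let $\xi_{a,j}$ be their Chern roots. Put
\[
\mathcal R(T)=\sum_W\int_W\operatorname{td}(W)\prod_{a,j}\frac1{1-T^a\exp(\xi_{a,j})}\in\Q(T).
\]

\begin{lemma}\label{lemma:lef}
For every $e\ge1$ we have $\sum_i(-1)^i\operatorname{tr}\big((f^e)^*\mid H^i(X,\cO_X)\big)=\mathcal R(q^e)$.
\end{lemma}

\begin{proof}
Let $m=\dim X$. An $m$-cycle $C$ on $X\times X$ has a class in the Hodge cohomology with supports $H^m_C(X\times X,\Omega^m)$, compatible with push-forward and refined pull-back (see \cite[\S3]{CR}). Let $c_i(C)$ be its component with coefficients in $p_i^*\omega_X$. Let $\Gamma$ be the graph of $f^e$ and $\Delta$ the diagonal. By the K\"unneth formula and Serre duality, the left-hand side equals $\int c_2(\Gamma)\cup c_1(\Delta)$. It is therefore a sum of local terms attached to the connected components of $\Gamma\cap\Delta$.

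By Lemma \ref{lemma:fixed}, $\Gamma\cap\Delta=Z\sqcup Z'$ with $Z'$ closed. Each component $W$ of $Z$ is a nondegenerate fixed submanifold, near which $f^e$ is regular. The theorem of Toledo and Tong \cite{TT} says that the local term of such a component is given by the Atiyah--Singer formula. This is the term of $W$ in $\mathcal R(q^e)$. It remains to show that $Z'$ contributes zero.

By Lemma \ref{lemma:fixed}(c), each $V$ centered in $Z'$ contains an element $g$ with $\sg^eg-g\notin\m_V$. By compactness for the constructible topology, finitely many $g$ suffice. Let $\pi:X'\to X$ be a smooth projective model on which they all define morphisms to $\mathbb P^1$. Let $\Gamma'$ and $\Delta'$ be the graph and the diagonal for $X'$. Then $\Gamma'\cap\Delta'$ has no point over $Z'$. Indeed, a valuation ring $V$ centered at such a point would satisfy $\sg^eg-g\in\m_V$ for each of our $g$ that lies in $V$.

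Now $(\pi\times\pi)_*\Gamma'=\Gamma$. The refined pull-back of $\Delta$ is $\Delta'+C$, where $C$ is a cycle on $X'\times_XX'$ none of whose components dominates the second factor. At the generic point of such a component, one of its $m$ local equations $u_i$ can be chosen to come from the second factor. Then $du_1\wedge\dots\wedge du_m$ has no component in $p_1^*\omega_{X'}$. A class in $H^m_C$ is determined at the generic points of $C$, so $c_1(C)=0$. By the projection formula, the contribution of $Z'$ equals that of the part of $\Gamma'\cap\Delta'$ over $Z'$, which is empty.
\end{proof}

The passage to the limit $T\to0$ below is the classical argument for circle actions \cite{Kos}.

\begin{proof}[Proof of Theorem \ref{thm:source}]
By Lemma \ref{lemma:lef}, $\mathcal R(q^e)=1$ for all $e\geq1$, so $\mathcal R=1$. At $T=0$ the factor $(1-T^a\exp\xi)^{-1}$ equals $1$ if $a>0$ and $0$ if $a<0$. Hence there is a component $W$ of $Z$ whose weights $a_1,\dots,a_r$ are all positive.

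Let $(A,\p)$ be the local ring of $X$ along $W$, and let $N>\max a_i$. By Lemma \ref{lemma:fixed}(a), applied at the closed points of $W$, a product of distinct factors $\sg-q^a$ annihilates $A/\p^N$. So there are regular parameters $t_i$ of $A$ with $\sg t_i\equiv q^{a_i}t_i$ modulo $\p^N$. Consider the monomial valuation of $A[x]_{(\p,x)}$ with weight $1$ for $x$ and $a_i$ for $t_i$. It is divisorial and invariant, with uniformizer $x$. Its residue field is generated over $k(W)$ by the classes of the $t_i/x^{a_i}$, which are fixed by $\sg$.
\end{proof}

\section{Characterization of trivial systems by curvatures}\label{sec:rat}

\subsection{Rationality of the formal solution}

We keep the hypotheses of Theorem \ref{thm:source}. After a finite extension of $K$, the valuation ring $V$ that it provides is defined over $K$. Its residue field $K'$ is then finitely generated over $\Q$. The eigenvalues $q^j$ of $\sg$ on the quotients $x^jV/x^{j+1}V$ are distinct. So the invariants of the completion of $V$ form a coefficient field. We obtain an embedding $L(x)\subset K'((x))$ in which $\sg$ fixes $K'$ and maps $x$ to $qx$.

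\begin{prop}\label{prop:rat}
The image of $L(x)$ is contained in $K'(x)$.
\end{prop}

\begin{proof}
Choose an integral model $\operatorname{Spec}\Lambda[x,y]$ of $L(x)$, with $y=(y_1,\dots,y_N)$, on which $x=0$ is an integral divisor that defines $V$ and meets every fiber. Inverting a function and adding its inverse to $y$, we may assume that
\[
\sg y=y+xG(x,y),\qquad G=G'/(1+xG''),
\]
with polynomials $G',G''$ over $\Lambda$. Let $\cB$ be the localization of $\Lambda[x,y]$ at $1+x\Lambda[x,y]$. The coordinates of $\sg^dy-y$ are divisible in $\cB$ by $x$ and by $q^d-1$. They are divisible by the product, since $\cB/(x)$ is a domain containing $\Lambda$. Write $y=\sum_{n\ge0}c_nx^n$ with $c_n\in K'^N$. For all $d,n\ge1$ we obtain
\begin{equation}\label{eq:rec}
(q^n-1)c_n=[x^{n-1}]\,G(x,y(x)),\qquad \frac{q^{dn}-1}{q^d-1}\,c_n=[x^{n-1}]\,G_d(x,y(x)),
\end{equation}
where $G_d\in\Lambda[Y][[x]]^N$ and $[x^{n-1}]$ denotes the coefficient of $x^{n-1}$.

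\emph{Step 1: a product formula.} We use a measured family $\Omega$ of absolute values of $K'$ such that $\log|c|_\tau$ is integrable, with integral $0$, for all $c\ne0$. If $q$ is transcendental, view $K'$ as a finite extension of some $k_0(q)$, and take its places over $k_0$. If $q$ is algebraic, view $K'$ as a finite extension of $\Q(\underline s)$, with $\underline s$ a transcendence basis. Take the extensions, weighted by local degrees, of the following absolute values (compare \cite{Mor}):
\begin{itemize}
\item the $p$-adic Gauss norms;
\item the evaluations at algebraically independent points of the unit torus, with the Haar measure;
\item $\mathrm M(D)^{-\operatorname{ord}_D}$, for $D\in\Z[\underline s]$ nonconstant and irreducible, taken up to sign, with Mahler measure $\mathrm M(D)$.
\end{itemize}
The product formula is immediate on primes and on the $D$, and it extends to $K'$ by taking norms. In both cases the set where $|q|_\tau\ne1$ has positive measure. In the second case this is Kronecker's theorem.

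Let $M_\tau$ be the maximum of $1$ and of the absolute values of the generators of $\Lambda$ and the coordinates of $c_0$. The next two steps prove that
\begin{equation}\label{eq:size}
|c_n|_\tau\le C_\tau^n\quad(n\ge1),\qquad\text{with $C_\tau\ge1$ and $\log C_\tau$ integrable.}
\end{equation}

\emph{Step 2: a bound at every place.} Write $G(x,c_0+Y)=\sum g_{j,\alpha}x^jY^\alpha$. Then $|g_{j,\alpha}|_\tau\le(\gamma_\tau M_\tau^\beta)^{1+j+|\alpha|}$, where $\beta$ is a constant, and $\gamma_\tau$ is a constant if $\tau$ is archimedean and $1$ otherwise. Iterating the first relation in \eqref{eq:rec} expresses $c_n$ as a sum over rooted trees, whose number is at most exponential in $n$. Each node $v$ has a label $n_v\geq1$ greater than the sum of the labels of its children, and the root has label $n$. The term of a tree is bounded by
\[
(\gamma_\tau M_\tau^\beta)^{2n}\prod_v|q^{n_v}-1|_\tau^{-1}.
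\]

We claim that the last product is at most $S_\tau^n$, where $S_\tau$ depends only on the restriction of $\tau$ to $\Q(q)$. This is Siegel's estimate \cite{Sie}, whose proof we recall. It is clear if $|q|_\tau\ne1$. If $|q|_\tau=1$, then $|q^n-1|_\tau\ge cn^{-b}$ for some $b,c>0$. This is Baker's theorem \cite{Bak} for archimedean $\tau$, and is elementary otherwise.

Given $\theta>0$, mark the nodes with $|q^{n_v}-1|_\tau<\theta$. Their labels, and the positive differences of their labels, are at least $\mu=(c/2\theta)^{1/b}$. A tree with at least one marked node has at most $2n/\mu-1$ of them. This follows by induction, applied to the subtrees at the highest marked nodes other than the root. If the root is marked and there is exactly one such subtree, one uses that its label is at most $n-\mu$. Summing over $\theta=2^{-j}$, $j\geq0$, proves the claim.

So a bound $|c_n|_\tau\le C_\tau^n$ holds at every $\tau$. For algebraic $q$, its logarithm is integrable over the archimedean places. It is also integrable over the places that are trivial on $\Q$, where $\gamma_\tau=S_\tau=1$.

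\emph{Step 3: the remaining places.} All but finitely many of the remaining places are ultrametric with $M_\tau=1$, and have residue characteristic either $0$ or an odd prime $p$ unramified in $\Q(q)$. If the residue of $q$ has infinite order, then $|c_n|_\tau\le1$ by \eqref{eq:rec}. Suppose that it has order $d$. For $d\nmid n$, the first factor in \eqref{eq:rec} has absolute value $1$. For $d\mid n$, the factor $(q^{dn}-1)/(q^d-1)$ has absolute value $|n/d|_\tau$. The right-hand sides are integral combinations of products of $c_{n_i}$ with $\sum n_i<n$. By induction,
\[
|c_n|_\tau\le\big|\lfloor n/d\rfloor!\big|_\tau^{-1}.
\]
We can thus take $C_\tau=1$ in residue characteristic $0$. Above $p$ we can take $\log C_\tau=\log p/(d_p(p-1))$, where $d_p$ is the least order of $q$ modulo a prime over $p$. The primes with $d_p\le D$ divide the numerator of the norm of $\prod_{d\le D}(q^d-1)$. So they satisfy $\sum\log p=O(D^2)$, and hence $\sum\log p/(p-1)=O(\log D)$. Dyadic summation gives $\sum_p\log p/(d_p(p-1))<\infty$. This proves \eqref{eq:size}.

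\emph{Step 4: the Borel--Dwork argument.} Fix a coordinate of $y$, and let $\Delta_n=\det(c_{i+j-1})_{1\le i,j\le n}$ be its Hankel determinants. By \eqref{eq:size}, the functions $n^{-2}\log|\Delta_n|_\tau$ have a common integrable upper bound.

Suppose $|q|_\tau\ne1$. The series $y$ converges near $0$, and $y(q^{\pm1}x)$ is a rational function of $x$ and $y(x)$. So $y$ is meromorphic on every disc. Therefore $n^{-2}\log|\Delta_n|_\tau\to-\infty$, by the estimate of Borel and Dwork \cite[\S4]{Dwo}.

If infinitely many $\Delta_n$ were nonzero, Fatou's lemma would contradict $\int_\Omega\log|\Delta_n|_\tau=0$. So $\Delta_n=0$ for large $n$, and $y$ is rational by Kronecker's criterion.
\end{proof}

\subsection{Proof of the main theorem}

\begin{lemma}\label{lemma:nonuni}
If $f$ has zero curvature and the variety is not uniruled, then $f=\id$.
\end{lemma}

\begin{proof}
We work over $k$. By \cite[\S4]{PS}, there is a projective $\Q$-factorial model $Y$ on which $f$ is an isomorphism in codimension one. So $f$ acts linearly on the finite dimensional space of $\Q$-divisors modulo algebraic equivalence. Choose a basis, and spread out the relations that give the matrix of this action. For general $s$, the map $f_s$ is an isomorphism in codimension one. The basis also stays independent, as intersection numbers show. Since $f_s$ has finite order, so has the matrix.

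A power of $f$ thus fixes an ample class, and so is an automorphism. The automorphisms fixing this class form an algebraic group. Its identity component is an abelian variety $A$, because $Y$ is not uniruled. Hence some power of $f$ is a point $P\in A(k)$. By \eqref{eq:order}, the order of $P_s$ divides that of $q_s$ for general $s$.

Suppose that $P$ has infinite order. By N\'eron's specialization theorem \cite[\S11.1]{Ser}, we can specialize to a number field, keeping $P$ and $q$ of infinite order. We now apply the theorem of Perucca \cite{Per} on products $G_1,G_2$ of abelian varieties and tori over a number field. It says that if the order of $P_2\in G_2$ divides that of $P_1\in G_1$ modulo almost all primes, then a nonzero multiple of $P_2$ is the image of $P_1$ under a homomorphism. Since $\operatorname{Hom}(\Gm,A)=0$, we get a contradiction.

So $f$ has finite order. This is also the order of $f_s$ for general $s$, and it equals $1$ by \eqref{eq:order} and \eqref{eq:coprime}.
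\end{proof}

\begin{proof}[Proof of {\rm(i)}$\Rightarrow${\rm(ii)} in Theorem \ref{thm:main}]
The map $f$ is birational by \eqref{eq:order}. Let $L_0\subset L$ be the function field of the base of the maximal rationally connected fibration. It is stable \cite[IV.5]{Kol96}, and this base is not uniruled \cite{GHS}. By Lemma \ref{lemma:nonuni}, $\sg$ is trivial on $L_0$.

We may now replace $K$ by $L_0$. The curvature is still zero, since the congruences hold wherever their terms are defined. So we may assume that the variety is rationally connected. Then $H^i(X,\cO_X)=0$ for $i>0$, and Theorem \ref{thm:source} and Proposition \ref{prop:rat} apply.

Let $H\in L$, and let $h(x)\in K'(x)$ be its image. The rational function $h(Tx)\in K'(x)(T)$ takes the value $\sg^nH\in L$ at $T=q^n$, for every $n\in\Z$. By interpolation it belongs to $L(T)$.
\end{proof}

\section{Characterization of the Galois groupoid by curvatures}\label{sec:groupoid}

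Let $M$ be a smooth geometrically integral $K$-variety, $x\neq0$ a rational function on $M$, and $f$ a dominant rational self-map with $x\circ f=qx$. The map $f$ need not be birational. The basic example is the system \eqref{eq:syst}, with $M=\mathbb A^1\times\mathbb A^\nu$.

Let $L_r$ be the function field of the bundle of $r$-jets of formal frames of $M$. Local transformations of $M$ act on frames by composition, so $f$ induces an endomorphism $\sg$ of $L_r$. The elements of $\Inv_r=L_r^\sg$ are the rational differential invariants of $f$.

We describe algebraic $D$-groupoids at the generic point, through their invariants, as in \cite[\S2]{CD}. Such a groupoid consists of the jets of transformations that preserve a family of subfields $\cI_r\subset L_r$, stable under changes of frame and total derivatives. Larger fields define smaller groupoids.

\begin{defn}
The \emph{Galois groupoid} $\Gal(f)$ is defined by the fields $\Inv_r$. Its \emph{transversal part} $\widetilde{\Gal}(f)$ is defined by the fields $\Inv_r(x)$. An algebraic $D$-groupoid \emph{contains the curvatures} if all its invariants are fixed by the curvatures.
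\end{defn}

The groupoid $\Gal(f)$ is the Zariski closure of the jets of the iterates of $f$ \cite[\S2]{CD}. The transversal part is obtained by adding the equation $\bar x=x$. Notice that $\Inv_r(x)$ contains the total derivatives of $x$ of order at most $r$, because their quotients by $x$ are invariants.

\begin{thm}\label{thm:katz}
For every $r\geq0$, the field of elements of $L_r$ fixed by the curvatures is $\Inv_r(x)$. Consequently $\widetilde{\Gal}(f)$ is the smallest algebraic $D$-groupoid that contains the curvatures.
\end{thm}

\begin{proof}
Let $L'$ be this field. It contains $\Inv_r$. It contains $x$, since $\sg^nx-x=(q^n-1)x$. It is $\sg$-stable and finitely generated over $K$, and $K$ is algebraically closed in it. By the remarks after Definition \ref{defn:curv}, $(L',\sg)$ has zero curvature. Theorem \ref{thm:main} gives $L'=L'^\sg(x)=\Inv_r(x)$.
\end{proof}

\begin{exa}
Infinitely many curvatures are not enough. Let $q$ be transcendental, and consider
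\[
y(qx)=\frac{1+x}{1-x}\,y(x).
\]
At a primitive $n$-th root of unity, the $n$-th curvature multiplies $y$ by $(1-(-x)^n)/(1-x^n)$. So $y$ is fixed at all roots of unity of even order. It is not fixed at those of odd order, and hence $y\notin\Inv_0(x)$.
\end{exa}

\subsection*{Comparison with known results}

For a linear system, Corollary \ref{cor:groth} is the triviality criterion of \cite{DV} and \cite[Theorem 2.1]{DH12}. We have used that criterion only for constant matrices. Theorem \ref{thm:katz} is the nonlinear counterpart of \cite[Theorem 2.4]{DH12}, with $\widetilde{\Gal}(f)$ in place of the parameterized generic Galois group. It concerns the algebraic groupoid. Granier's groupoid \cite{Gra} allows equations that are analytic in $Y$, and we do not compare the two groupoids for nonlinear systems.

When $f$ is a translation on a torus or an abelian variety, Theorem \ref{thm:main} is a statement of the type studied in the support problem \cite{CS,Per}. There the congruences are only required modulo primes. For algebraic $q$ we use the full modulus $\phi_v$, as \cite{DV,DH12} do. We do not know whether, in this case, condition \eqref{eq:order} alone implies the conclusion of Theorem \ref{thm:main}.

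\end{document}
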